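\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}

\title{Mixing times of asymmetric exclusion processes\\ from flux estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider exclusion processes with finite range jumps and non-zero drift on a circle of $N$ sites, at a density bounded away from $0$ and $1$. We prove that their mixing time and their relaxation time are of order $N^{3/2}$, as predicted by Kardar-Parisi-Zhang universality, and that there is no cutoff. For the totally asymmetric nearest neighbour process, the mixing time was found by Schmid and Sly. We compare the general semigroup with that one by means of a flux and of a weight solving a Riccati equation, adapting a method of Helffer and Sj\"ostrand. The comparison calls for an upper bound on the totally asymmetric transition probabilities between arbitrary configurations, which we also establish.
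\end{abstract}
\tableofcontents

\section{Introduction}\label{int}

Let $\Omega$ be the set of configurations $\eta\in\{0,1\}^{\Z/N\Z}$ with $k$ particles, and put $l=N-k$, $\rho=k/N$. We denote by $\pi$ the uniform probability on $\Omega$, and by $(\cdot|\cdot)$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\pi)$. Let $\eta^{a,b}$ be obtained from $\eta$ by exchanging $\eta_a$ and $\eta_b$, and let
$$J_{a,b}f(\eta)=\eta_a(1-\eta_b)\big(f(\eta^{a,b})-f(\eta)\big).$$
The exclusion process with jump rates $p:\Z\setminus\{0\}\to[0,+\infty[$ has the generator
\begin{equation}\label{gen}
A=\sum_{a}\sum_{r}p(r)J_{a,a+r}.
\end{equation}
We assume that the support of $p$ is finite and generates the group $\Z$, and that the drift $\sum rp(r)$ is not zero. The simplest example is the totally asymmetric simple exclusion process (TASEP), with generator $A_0=\sum_aJ_{a,a+1}$.

Write $S(t)=e^{tA}$ and $S_0(t)=e^{tA_0}$. If the initial law is $\mu$, the law at time $t$ is $\mu S(t)$. With $d(t)=\max_\mu\|\mu S(t)-\pi\|_{TV}$, and with $L^2_0$ the space of functions of mean zero, we put
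$$t_{\rm mix}(A)=\inf\{t;\,d(t)\le1/4\},\qquad t_{\rm rel}(A)=\inf\{t;\,\|S(t)\|_{\mathcal L(L^2_0)}\le1/2\},$$
$$\frac1{r(A)}=\sup_{\Re z>0}\|(z-A)^{-1}\|_{\mathcal L(L^2_0)}.$$
Recall that
\begin{equation}\label{easy}
\frac1{2r(A)}\le t_{\rm rel}(A)\le\frac3{r(A)},\qquad t_{\rm rel}(A)\le4\,t_{\rm mix}(A).
\end{equation}
The first inequality comes from the Laplace transform. The second is a consequence of Wei's form of the Gearhart-Pr\"uss theorem \cite{W,HS}, which gives $\|S(t)\|_{\mathcal L(L^2_0)}\le5e^{-r(A)t}$. For the third, interpolation between $L^1$ and $L^\infty$ gives $\|S(t)\|_{\mathcal L(L^2_0)}\le2d(t)^{1/2}$, and $d(4t_{\rm mix})\le1/16$.

The symmetric part of $A$ has a spectral gap of order $N^{-2}$. According to Kardar-Parisi-Zhang universality, any non-zero drift should nevertheless bring the process to equilibrium on the shorter time scale
$$T=N^{3/2}.$$
For nearest neighbour jumps, this exponent appears in the Bethe ansatz computations of Gwa-Spohn \cite{GS} and Kim \cite{Ki}. The rigorous study of the mixing time goes back to Fill \cite{Fi}. For TASEP, Baik and Liu \cite{BL1} described the fluctuations at times of order $T$, and Schmid and Sly \cite{SS} proved:

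\begin{theorem}\label{thSS}
There is a constant $C$ such that, for $N$ large and $0<k<N$,
$$C^{-1}N^2\min(k,l)^{-1/2}\le t_{\rm mix}(A_0)\le CN^2\min(k,l)^{-1/2}.$$
\end{theorem}

Their proof uses last passage percolation, which is lost as soon as backward or longer jumps are allowed. For all the other processes (\ref{gen}), including the partially asymmetric nearest neighbour one, the best upper bound known to us is $\cO(N^2\log N)$. It follows from the logarithmic Sobolev inequality for the symmetric part \cite{LY,DS} and takes no account of the drift.

We shall prove the predicted bound for all these processes. Only two properties of the Markov generator $A$ will be used. Let $\nabla_af(\eta)=f(\eta^{a,a+1})-f(\eta)$ and $\cE(f)=\sum_a\|\nabla_af\|^2$, and let $R\ge4$ be an integer.
\begin{itemize}
\item[(H1)] $A=A_0+\sum_{j\in\Z/N\Z}B_j$, where each matrix $B_j$ has entries bounded by $R$ and vanishing row and column sums, and $B_j(\eta,\eta')=0$ unless $\eta=\eta'$ outside $I_j=\{j,\dots,j+R\}$.
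\item[(H2)] $\cE(f)\le-R\,(Af|f)$ for all real $f$.
\end{itemize}
After a reflection and a change of the time unit which make the drift equal to $1$, the generator (\ref{gen}) has these properties with $R=R(p)$; see Subsection \ref{flux}. One may also add exchanges across the bonds $\{j,j+1\}$, at bounded rates depending on $j$ and on the other nearby sites. Thus neither monotonicity nor translation invariance is required of $A$. Our main result is:

\begin{theorem}\label{main}
Let $R\ge4$ and $\delta>0$. There is a constant $C$ such that, if $N\ge C$, $\delta\le\rho\le1-\delta$ and $A$ satisfies {\rm(H1)}, {\rm(H2)}, then
\begin{equation}\label{eqmain}
C^{-1}N^{3/2}\le t_{\rm mix}(A),\ t_{\rm rel}(A),\ 1/r(A)\le CN^{3/2}.
\end{equation}
In particular, the non-zero eigenvalues of $A$ have real part at most $-N^{-3/2}/C$. Moreover, $\limsup_{N\to\infty}d(\epsilon N^{3/2})<1$ for every $\epsilon>0$, so there is no cutoff.
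\end{theorem}

The method comes from the work of Helffer and Sj\"ostrand \cite{HS} on semigroup bounds. They pair a forward solution with a backward solution of the adjoint equation. This pairing, the flux, converts estimates integrated in time into estimates at a fixed time, and the best weights in those estimates are found from a Riccati equation. Here the forward solution will evolve under $A$ and the backward one under $A_0$. The flux is then no longer constant, but its variation is controlled by the dissipation.

To state the resulting estimate, put $\Ent(f\pi)=\pi(f\log f)$, and let $\dist(\eta,\eta')=\frac12\sum_a|\eta_a-\eta'_a|$.

\begin{theorem}\label{basic}
Assume {\rm(H1)}, {\rm(H2)} and $N>2R$. There is a constant $C=C(R)$ with the following properties for all $t\ge0$.

\noindent(a) For every real $f$,
$$\|S(t)f-S_0(t)f\|^2\le C\big(\|f\|^2-\max(\|S(t)f\|^2,\|S_0(t)f\|^2)\big).$$
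Consequently $t_{\rm rel}(A)/t_{\rm rel}(A_0)$ lies between two positive constants depending only on $R$.

\noindent(b) If $\mu$ is a probability and $\phi:\Omega\to\mathbb R$ is $\Lambda$-Lipschitz for $\dist$, with $\Lambda\ge1$, then
\begin{equation}\label{eqbasic}
\mu\big(S(t)\phi\big)\le\log\mu\big(S_0(t)e^\phi\big)+C\Lambda\big(\Ent(\mu)-\Ent(\mu S(t))\big).
\end{equation}
\end{theorem}

Part (a) does not suffice for the mixing time, since the density of a point mass has an exponentially large norm. Part (b) says that, unless the entropy drops, the process avoids every set whose neighbourhood is very unlikely for TASEP. We therefore need a large deviation estimate for TASEP, which Theorem \ref{thSS} does not provide.

\begin{proposition}\label{small}
Let $\delta\le\rho\le1-\delta$. There are $c_0\in]0,1]$ and $H_1$, depending only on $\delta$, such that for $H_1\le H\le N$, for every probability $\mu\le e^H\pi$ and every set $E$ with $\pi(E)\le e^{-H/4}$,
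$$\big(\mu S_0(H^{-1/10}T)\big)(E)\le e^{-c_0H}.$$
\end{proposition}

Several ingredients are taken from earlier work. The sector inequality (\ref{sector}) below is that of Varadhan \cite{Va}. It was used to compare resolvents by Sethuraman \cite{Se}, with an application to superdiffusivity by Quastel and Valk\'o \cite{QV}, and to compare semigroups on the line by Quastel and Sarkar \cite{QS}. The argument of \cite{QS} is close to our proof of (a). The propagation of Lipschitz bounds on logarithms by a coupling is used in \cite{CMS}. Our factorization of the determinant of \cite{BL1} is of the kind found in \cite{BL2}. Hitting times and bridges of a random walk enter related formulas in \cite{MQR,MP,BLL}. The disjoint corridors of the appendix follow Ganguly and Hegde \cite{GH}.

Theorem \ref{basic} is proved in Section \ref{s2}, and Proposition \ref{small} in Section \ref{s3} and the appendix. In Section \ref{s4} we choose $\phi$ and deduce Theorem \ref{main}. Positive constants $c,C$, and those implicit in $\cO$ and $\asymp$, depend only on $R$ and $\delta$. From Section \ref{s3} on, $N$ is large and $\delta\le\rho\le1-\delta$.

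\section{Proof of Theorem \ref{basic}}\label{s2}

\subsection{Flux}\label{flux}
We first check the assumptions for (\ref{gen}) with drift $1$. The row sums of $J_{a,b}$ vanish, and its column sum at $\eta$ is $\eta_b-\eta_a$. Hence (H1) holds with
$$B_j=\sum_{r>0}\Big(p(r)J_{j,j+r}+p(-r)J_{j+r,j}-\big(p(r)-p(-r)\big)\sum_{a=j}^{j+r-1}J_{a,a+1}\Big).$$
Further, $-(Af|f)=\frac14\sum_{a,r}p(r)\|f(\eta^{a,a+r})-f\|^2$. The transposition $(a,a+1)$ is a product of a bounded number of nearby transpositions $(b,b+r)$ with $p(r)>0$, and (H2) follows.

Now assume (H1), (H2). Then $\pi$ is invariant and the chain is irreducible. If $\partial_su=Au$ and $\partial_su^*=-A_0^*u^*$, the flux satisfies
\begin{equation}\label{eqflux}
\partial_s(u|u^*)=((A-A_0)u|u^*).
\end{equation}
For each $j$, split $\Omega$ into the classes $\cC$ of configurations which agree outside $I_j$, and write $\sum'=|\Omega|^{-1}\sum_j\sum_\cC$. A class has at most $2^{R+1}$ elements. By (H1), we can subtract constants from $f$ and $g$ on each class without changing $(B_jg|f)$. Thus
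\begin{equation}\label{osc1}
|((A-A_0)g|f)|\le C{\sum}'\osc_\cC f\,\osc_\cC g.
\end{equation}
Each class is connected by the jumps of $A_0$ inside $I_j$, if we forget their orientation. Therefore, for $f\ge0$,
\begin{equation}\label{osc2}
{\sum}'(\min_\cC f)(\osc_\cC g)^2\le C\sum_a\pi\big(f\,\eta_a(1-\eta_{a+1})(\nabla_ag)^2\big).
\end{equation}
In particular $\sum'(\osc_\cC g)^2\le C\cE(g)$, and
\begin{equation}\label{sector}
|((A-A_0)g|f)|\le C\cE(f)^{1/2}\cE(g)^{1/2}.
\end{equation}

\subsection{$L^2$ estimate}
Take $u(s)=S(s)f$ and $u^*(s)=S_0(t-s)^*g$. By (H2), which also holds for $A_0$,
$$\int_0^t\cE(u)\,ds\le C(\|f\|^2-\|S(t)f\|^2),\qquad\int_0^t\cE(u^*)\,ds\le C\|g\|^2.$$
Integrating (\ref{eqflux}) and using (\ref{sector}), we get
$$|(S(t)f-S_0(t)f|g)|\le C(\|f\|^2-\|S(t)f\|^2)^{1/2}\|g\|.$$
The same holds with $A$ and $A_0$ exchanged, which proves the inequality in (a).

Let $t=t_{\rm rel}(A_0)$, $f\in L^2_0$ and $\|f\|=1$. Then $\theta=\|S(t)f\|$ satisfies $\theta\le\frac12+C(1-\theta^2)^{1/2}$, so $\theta\le1-c$. Iterating, we find $t_{\rm rel}(A)\le Ct_{\rm rel}(A_0)$. The opposite bound is obtained in the same way.

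\subsection{From $L^2$ to entropy bounds}
We now use the weight $\phi_s=\log\big(S_0(t-s)e^\phi\big)$. It solves the Riccati type equation
\begin{equation}\label{ric}
\partial_s\phi_s+A_0\phi_s+\Xi_s=0,\qquad\Xi_s=\sum_a\eta_a(1-\eta_{a+1})\big(e^{\nabla_a\phi_s}-1-\nabla_a\phi_s\big).
\end{equation}
When two copies of TASEP are run with the same clocks on the bonds, their distance never increases. Hence $\phi_s$ is $\Lambda$-Lipschitz for every $s$. Notice that $e^x-1-x\ge x^2/(3\Lambda)$ for $|x|\le\Lambda$.

Let $f_s\pi=\mu S(s)$. On each class,
$$\osc f_s=2(\min\sqrt{f_s})\osc\sqrt{f_s}+(\osc\sqrt{f_s})^2,\qquad\osc\phi_s\le C\Lambda.$$
From (\ref{ric}), (\ref{osc1}) and (\ref{osc2}) we obtain
\begin{align*}
\partial_s(\phi_s|f_s)&=((A-A_0)\phi_s|f_s)-(\Xi_s|f_s)\\
&\le C\cE(\sqrt{f_s})^{1/2}\big(\Lambda(\Xi_s|f_s)\big)^{1/2}+C\Lambda\cE(\sqrt{f_s})-(\Xi_s|f_s)\\
&\le C\Lambda\cE(\sqrt{f_s}).
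\end{align*}
On the other hand, (H2) and the inequality $\log y\le2(\sqrt y-1)$ give, for $s>0$,
\begin{equation}\label{diss}
\partial_s\Ent(f_s\pi)=(A\log f_s|f_s)\le2(A\sqrt{f_s}|\sqrt{f_s})\le-c\,\cE(\sqrt{f_s}).
\end{equation}
We integrate both estimates over $[0,t]$. Since $\mu(\phi_0)\le\log\mu(S_0(t)e^\phi)$ by Jensen's inequality, we get (\ref{eqbasic}).

\section{Transition probabilities}\label{s3}

\subsection{Introduction}
This section deals with TASEP only. We lift a configuration to an increasing sequence of integers $x=(x_j)_{j\in\Z}$, the positions of the particles, with $x_{j+k}=x_j+N$. Particles whose labels agree modulo $k$ jump together. Let $x(t)$ be the lifted process and $P_t(x,y)$ its transition probability. Put
$$\lambda_j(x)=x_j-j,\qquad h(j,n)=n-jl/k,\qquad h_j(x)=h(j,\lambda_j(x))=x_j-j/\rho.$$
The sequence $\lambda_j$ is non-decreasing, and particle $j$ can jump when $\lambda_j<\lambda_{j+1}$. The sequence $h_j$ is periodic. We denote its minimum by $m(x)$ and its maximum by $M(x)$.

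Throughout the section, $t=\tau T$ with $0<\tau\le1$. Proposition \ref{small} will follow from the next three statements.

\begin{proposition}\label{kernel}
Define $u$ by $M(y)-m(x)=(1-\rho)t+u\sqrt N$, and let $u_+=\max(u,0)$. Then
$$P_t(x,y)\le\frac1{\sqrt N\,|\Omega|}\exp\big(C|u|+C(1+u_+)^{5/2}\tau^{-3/2}\big).$$
\end{proposition}

\begin{lemma}\label{slow}
For every $x$ and every $u\ge0$,
$$\PP_x\big(m(x(t))-m(x)\le(1-\rho)t-u\sqrt N\big)\le Ce^{-cu}.$$
\end{lemma}

\begin{lemma}\label{fast}
There is $C_1\ge1$ such that, if $\tau\ge N^{-1/10}$ and $K$ is an integer with $\tau^{-2}\le K\le\sqrt N$, then for all $x$ and $j$,
$$\PP_x\big(h_j(x(t))-m(x)\ge(1-\rho)t+C_1K\tau\sqrt N\big)\le\exp(-K^{5/2}\tau).$$
\end{lemma}

Lemma \ref{fast} is proved in the appendix. For Proposition \ref{kernel} we start from \cite[Proposition 5.1]{BL1}. Let $Q(w)=w^k(1-w)^l$ and $D_w=we^{-tw}/(N(w-\rho))$. After the change $w\mapsto-w$, that formula reads
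\begin{equation}\label{BL}
P_t(x,y)=\oint\det\Big[\sum_{Q(w)=z}D_w\,w^{j-i}(1-w)^{\lambda_j(x)-\lambda_i(y)}\Big]_{i,j=1}^k\frac{dz}{2\pi iz},
\end{equation}
where the contour is a circle centred at $0$. We take
$$|z|=z_c/e,\qquad z_c=Q(\rho)\asymp\frac1{\sqrt N\,|\Omega|}.$$

\subsection{The roots}
We have $|Q(a+ib)|\ge Q(a)(1+b^2)^{N/2}$ for $0<a<1$. Consequently
\begin{equation}\label{strip}
|z/Q(a+ib)|\le\tfrac12(1+b^2)^{-N/2}\quad\hbox{for }|a-\rho|\le c/\sqrt N.
\end{equation}
The roots of $Q(w)=z$ are thus simple and lie outside this strip. Letting $z$ tend to $0$, we see that $k$ of them lie to its left and $l$ to its right. Call these sets $W_-$ and $W_+$. All roots satisfy $|w|\asymp|1-w|\asymp1$. The number $q_w=|1-w|/(1-\rho)$ is larger than $1$ on $W_-$. It is smaller than $1$ on $W_+$, where $|w|>\rho$.

\begin{lemma}\label{WH}
Let $\gamma=\sum_{v\in W_-}\log|1-v|$. Then $\gamma=\cO(N^{-1/2})$ and
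$$-\Re\sum_{v\in W_-}v=(1-\rho)\gamma+\cO(N^{-3/2}),\qquad\prod_{v\in W_-,\,w\in W_+}|w-v|\asymp e^{2l\gamma}.$$
\end{lemma}

\begin{proof}
In the strip we have $\log(1-z/Q)=\alpha+\beta$, where
$$\alpha(s)=\sum_{v\in W_-}\log\frac{s-v}s,\qquad\beta(s)=\sum_{w\in W_+}\log\frac{w-s}{1-s}$$
extend holomorphically to the right and to the left respectively, and vanish at infinity. Put
$$I[F]=\frac1{2\pi i}\int_{\rho-i\infty}^{\rho+i\infty}F(s)\log(1-z/Q(s))\,ds.$$
By Cauchy's formula, $\alpha(w)=I[1/(w-s)]$ for $\Re w>\rho$ and $\beta(w)=I[1/(s-w)]$ for $\Re w<\rho$. Hence $\gamma=\Re I[1/(1-s)]$, which is $\cO(N^{-1/2})$ by (\ref{strip}), and $-\sum v=I[1]$.

We also have $I[Q'/Q]=0$, as the integrand has the primitive $\sum_{n\ge1}(z/Q)^n/n^2$. Here
$$\frac{Q'}Q=\frac ks-\frac l{1-s}=\frac{N(\rho-s)}{s(1-s)}.$$
It follows that
$$I[1]-(1-\rho)I\Big[\frac1{1-s}\Big]=-I\Big[\frac{(s-\rho)^2}{s(1-s)}\Big]=\cO(N^{-3/2}).$$
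Finally, the logarithm of the product in the statement is $l\gamma+\Re\sum_v\beta(v)$, and
$$\sum_v\beta(v)=I[k/s+\alpha'(s)]=l\alpha(1)+I[\alpha'].$$
Move the line of integration in the formula for $\alpha$ to the left edge of the strip. This shows that $\alpha'=\cO(\sqrt N)$ on $\Re s=\rho$, so $I[\alpha']=\cO(1)$.
\end{proof}

We next parametrize each root by the real number $s_w=\cO(1)$ for which
\begin{equation}\label{param}
|w|=\rho\,e^{(1-\rho)s_w-1/N},\qquad q_w=e^{-\rho s_w-1/N}.
\end{equation}
Then $\pm s_w>0$ on $W_\pm$. Since $2\Re w=1+|w|^2-|1-w|^2$, we can write $\Re w+(1-\rho)\log q_w=\vartheta(s_w)$, where
$$\vartheta'(s)=\rho(1-\rho)\Big(e^{-2/N}\big(\rho e^{2(1-\rho)s}+(1-\rho)e^{-2\rho s}\big)-1\Big).$$
For bounded $s$ we have $cs^2-C/N\le\vartheta'(s)\le Cs^2$. At a root,
$$\vartheta'(s_w)=(1-\rho)|w|^2+\rho|1-w|^2-\rho(1-\rho)=|w-\rho|^2\ge c/N.$$
With $\xi_w=\sqrt N|s_w|$, we conclude that
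\begin{equation}\label{cubic}
\xi_w\asymp\sqrt N|w-\rho|\ge c,\qquad\pm t\big(\vartheta(s_w)-\vartheta(0)\big)\ge c\tau\xi_w^3-C\xi_w\ \hbox{ on }W_\pm.
\end{equation}
The inequality of arithmetic and geometric means gives $|Q(w)|\le z_ce^{CN|w-\rho|^2}$ on $\mathbb C$, while $|Q(\rho)-z|\ge z_c/2$. By Jensen's formula,
\begin{equation}\label{count}
\#\{w\in W_-\cup W_+;\ \xi_w\le\xi\}\le C\xi^2,\qquad\xi>0.
\end{equation}

\subsection{On harmonic functions}
Let $\Phi_x$ be the matrix with entries $w^j(1-w)^{\lambda_j(x)}$, with one row for each root $w$ and with columns $0\le j<k$. We use the same formula to define column $j$ for any $j\in\Z$, so that column $j+k$ is $z$ times column $j$. Let $\Phi_x^\pm$ be the blocks with rows in $W_\pm$, and put $\Psi(x)=\det\Phi^-_x$.

Let $x^0$ be the configuration with $\lambda_j=0$ for $0\le j<k$. Then $\Psi(x^0)$ is a non-vanishing Vandermonde determinant, and $m(x^0)=-l+\cO(1)$.

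Consider the walk on $\Z^2$ with steps $(1,0)$ and $(0,1)$, of probabilities $\rho$ and $1-\rho$. For each root $w$, the function
$$e_w(j,n)=\Big(\frac w\rho\Big)^j\Big(\frac{1-w}{1-\rho}\Big)^n,\qquad|e_w(j,n)|=e^{-j/k}q_w^{h(j,n)},$$
is harmonic for this walk. Along the walk, $h$ has centred increments. So the walk started in $U_x=\{(j,n);\,n<\lambda_j(x)\}$ leaves this set almost surely, and it does so at a point $(j,\lambda_j(x))$. For $v\in W_-$, the function $e_v$ stays bounded until then, so optional stopping applies to it.

\begin{lemma}\label{ground}
We have $|\Psi(x)/\Psi(x^0)|\asymp e^{\gamma(m(x)+l)}$. When $z=z_c/e$, the quotient $\Psi(x)/\Psi(x^0)$ is positive and $\gamma\le-c/\sqrt N$.
\end{lemma}

\begin{proof}
Let $x'$ be obtained from $x$ by a jump of particle $j$. On the cylinder $\Z^2/\Z(k,l)$, the set $U_{x'}$ is $U_x$ together with the point $X=(j,\lambda_j(x))$. Apply optional stopping to $e_v$, $v\in W_-$, for the walk started at $X$ and stopped on leaving $U_{x'}$. This expresses column $j$ of $\Phi_x^-$ in terms of the columns of $\Phi^-_{x'}$. The walk exits in a column congruent to $j$ exactly when it makes a vertical step from a translate of $X$. Hence
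$$\Psi(x)=\mathcal G\,\Psi(x'),$$
where $\mathcal G$ is the sum over all closed paths at $X$ in $U_{x'}$ on the cylinder, a path of length $nN$ having the weight $z^n$.

Decompose these paths at their returns to $X$. We get $\mathcal G=(1-\mathcal F)^{-1}$ with $|\mathcal F|\le1/e$. In $\log\mathcal G=\sum_r\mathcal F^r/r$, each non-trivial path is counted with its weight divided by its number of returns. By cyclic rotation,
$$\log\mathcal G=\sum_{n\ge1}\frac{z^n}{nN}\,\#\{\hbox{rooted closed paths of length $nN$ in $U_{x'}$ that visit $X$}\}.$$
Such a path is given by its root $(i,a)$, $0\le i<k$, and by an up-right path $\omega$ from $0$ to $n(k,l)$. It lies in $U_x$ if and only if
$$a<a_x(i,\omega):=\min_{(j',n')\in\omega}\big(\lambda_{i+j'}(x)-n'\big).$$
We arrive at
\begin{equation}\label{loop}
\Psi(x')=\Psi(x)\exp\Big(-\sum_{n\ge1}\frac{z^n}{nN}\sum_{i,\omega}\big(a_{x'}(i,\omega)-a_x(i,\omega)\big)\Big).
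\end{equation}
Any two lifted configurations lead to a common one, so (\ref{loop}) holds for all $x,x'$.

The first coordinate of $\omega$ takes all values modulo $k$. Therefore
$$|a_x(i,\omega)-m(x)-il/k|\le\max_\omega|h|.$$
There are $\binom{nN}{nk}\asymp z_c^{-n}(nN)^{-1/2}$ paths $\omega$. The mean of $\max_\omega|h|$ over them is $\cO(\sqrt{nN})$, by the usual bound for the maximum of a random walk bridge. The exponent in (\ref{loop}) is thus
$$\Gamma\,(m(x')-m(x))+\cO(1),\qquad\Gamma=-\rho\sum_{n\ge1}\binom{nN}{nk}\frac{z^n}n.$$
Adding an integer $b$ to all the $x_j$ multiplies $|\Psi|$ by $e^{b\gamma}$. Letting $b\to\infty$, we find $\Re\Gamma=\gamma$, and all the assertions follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{slow}]
Take $z=z_c/e$. Increasing $\lambda_j$ by $1$ multiplies the entries of column $j$ by $1-v$. If $\lambda_j=\lambda_{j+1}$, this subtracts column $j+1$ from column $j$ and does not change $\Psi$. We may therefore include the forbidden jumps when computing $A_0\Psi$, and we get $A_0\Psi=-(\sum_{W_-}v)\Psi$. By Lemmas \ref{ground} and \ref{WH},
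$$\mathbb E_x\exp\big(\gamma[m(x(t))-m(x)-(1-\rho)t]\big)\le C.$$
Since $\gamma\le-c/\sqrt N$, Markov's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{refl}
The matrix $\cR_x=\Phi_x^+(\Phi_x^-)^{-1}$ satisfies $|\cR_x(w,v)|\le C(q_w/q_v)^{m(x)}$.
\end{lemma}

\begin{proof}
Write $m=m(x)$ and fix $w\in W_+$. The function $F=\sum_v\cR_x(w,v)e_v$ agrees with $e_w$ at all the points $(j,\lambda_j(x))$. As $q_w<1$, optional stopping gives
\begin{equation}\label{Fb}
|F(j,n)|\le e^{-j/k}q_w^m\quad\hbox{when }h(j,n)<m.
\end{equation}
We extract the coefficient of $e_v$ by a flux. Let $\epsilon=|v-\rho|=\cO(1)$. Choose a smooth function $\chi$, equal to $1$ on $]-\infty,m-1-1/\epsilon]$ and to $0$ on $[m-1,+\infty[$, with $\chi'=\cO(\epsilon)$ and $\chi''=\cO(\epsilon^2)$. Put
$$\kappa(h)=v\chi(h+l/k)+(1-v)\chi(h-1)-\chi(h),\qquad[F]=\sum_{X\in\Z^2/\Z(k,l)}\kappa(h(X))\frac{F(X)}{e_v(X)}.$$

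The function $\kappa(h)/e_v$ is the image of $\chi(h)/e_v$ under the transpose of the generator of the walk. By summation by parts, $[e_{v'}]$ is unchanged when $\chi$ is modified on a compact set. Now replacing $\chi$ by $\chi(\cdot-1)$ multiplies $[e_{v'}]$ by $(1-v')/(1-v)$. Hence $[e_{v'}]=0$ for $v'\ne v$. Telescoping along the $l$ rows and the $k$ columns of the cylinder, we find $[e_v]=-vl+(1-v)k=N(\rho-v)$.

By Taylor's formula, $\kappa=\rho^{-1}(v-\rho)\chi'+\cO(\epsilon^2)=\cO(\epsilon^2)$. The sum $[F]$ has $\cO(N/\epsilon)$ non-zero terms, all with $m-C/\epsilon\le h<m$. Since $q_v\le1+C\epsilon$, (\ref{Fb}) yields
$$N\epsilon\,|\cR_x(w,v)|=|[F]|\le CN\epsilon\,(q_w/q_v)^m.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{kernel}}
Let $\check y_j=-y_{-j}$, so that $\lambda_{-i}(\check y)=-\lambda_i(y)$ and $m(\check y)=-M(y)$. The determinant in (\ref{BL}) has the modulus
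$$|z|^{1-k}\,\big|\det\big(\Phi_{\check y}^{\sf T}\,{\rm diag}(D_w)\,\Phi_x\big)\big|.$$
We expand it by the Cauchy-Binet formula, as a sum over the sets of $k$ roots.

\paragraph{Step 1: the set $W_-$.} We have
$$|\Psi(x^0)|^2=\prod_{v\in W_-}|Q'(v)|\Big/\prod_{v\in W_-,\,w\in W_+}|w-v|,\qquad|D_vQ'(v)|=\frac{|z|e^{-t\Re v}}{|1-v|}.$$
By Lemmas \ref{WH} and \ref{ground}, the modulus of the term indexed by $W_-$ is
\begin{equation}\label{lead}
|z|^{1-k}|\Psi(x)\Psi(\check y)|\prod_{W_-}|D_v|\asymp|z|e^{\gamma(m(x)-M(y)+(1-\rho)t)}\le\frac{Ce^{C|u|}}{\sqrt N\,|\Omega|}.
\end{equation}

\paragraph{Step 2: the other sets.} Replace $V_-\subset W_-$ by $V_+\subset W_+$, where both have $r$ elements. Up to a sign, the minor of $\Phi_x$ is then multiplied by the minor of $\cR_x$ with rows $V_+$ and columns $V_-$, and similarly for $\check y$. By Lemma \ref{refl} and Hadamard's inequality, the modulus of the term, divided by the left hand side of (\ref{lead}), is at most
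$$C^rr^r\,\frac{\prod_{V_+}d_w}{\prod_{V_-}d_w},\qquad d_w=|D_w|\,q_w^{m(x)-M(y)}.$$
By (\ref{param}) and (\ref{cubic}), up to a factor independent of $w$, which cancels in the quotient,
$$d_w\asymp\xi_w^{-1}\exp\big(-t(\vartheta(s_w)-\vartheta(0))+\rho u\sqrt Ns_w\big).$$
By (\ref{count}), $r^r\le e^rr!\le\prod_{V_+}C\xi_w^2$. As $\xi_w\ge c$, constants and powers of $\xi_w$ are bounded by $e^{C\xi_w}$. The sum over all $V_\pm$ is therefore at most
$$\prod_{w\in W_-\cup W_+}\big(1+e^{a\xi_w-c\tau\xi_w^3}\big),\qquad a=C(1+u_+).$$
Let $\xi_*=(2a/(c\tau))^{1/2}$. By (\ref{count}), the roots with $\xi_w\le\xi_*$ contribute at most $Ca\xi_*^3$ to the logarithm of this product, and the others at most $\sum e^{-a\xi_w}\le C$. Since $a\xi_*^3\asymp(1+u_+)^{5/2}\tau^{-3/2}$, the proposition follows.

\subsection{Application to small sets}
We now prove Proposition \ref{small}. Let $\tau=H^{-1/10}$ and $K=\lfloor(\epsilon H/\tau)^{2/5}\rfloor$, where $\epsilon\in]0,1[$ is fixed below. For $H\ge H_1(\epsilon)$, Lemma \ref{fast} applies and $\epsilon H/2\le K^{5/2}\tau\le\epsilon H$. Lift the initial configuration to $x$, and define the random variable $u$ as in Proposition \ref{kernel}, with $y=x(t)$.

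Consider first the event $-\epsilon H\le u\le2C_1K\tau$. The values of $M$ on the lifts of a given configuration are spaced by $1/\rho$, so at most $CH\sqrt N$ lifts are compatible with this event. By Proposition \ref{kernel}, the probability that it occurs and that the final configuration lies in $E$ is at most $CHe^{C\epsilon H}\pi(E)$, with $C$ independent of $\epsilon$. We fix $\epsilon$ so that this is at most $e^{-H/8}$ for large $H$.

By Lemma \ref{slow}, the event $u<-\epsilon H$ has probability at most $Ce^{-c\epsilon H}$.

Finally, apply Lemma \ref{fast} to the first $\lceil H^2\rceil$ positive multiples $j'$ of $\lceil k/H^2\rceil$. Outside an event of probability at most $\lceil H^2\rceil e^{-\epsilon H/2}$, the inequality $u>2C_1K\tau$ forces $h_j(y)>h_{j'}(y)+\sqrt N$ for some $j\le j'\le j+k/H^2$. The final configuration then has an arc of some length $1\le L\le N/H^2$ with more than $\rho L+\rho\sqrt N$ particles.

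This last event has $\pi$-measure at most $CH^2e^{-cH^2}$. Indeed, every such arc lies in one of $\cO(H^2)$ fixed arcs of length $\cO(N/H^2)$. On each of these, $\pi$ has a bounded density with respect to the Bernoulli product measure of parameter $\rho$, and the maximal form of Hoeffding's inequality applies. Since $\mu S_0(t)\le e^H\pi$, the event has probability at most $e^{-H}$. Adding the contributions, we get Proposition \ref{small}.

\section{Choice of the weight in Theorem \ref{basic}}\label{s4}

\subsection{Preliminaries}
We would like $\phi$ to be large where the density is large. Since $\phi$ has to be Lipschitz, we must control a neighbourhood of that set. A counting argument loses a factor $\log N$ in the radius, which we can only afford when $H$ is large. For smaller $H$ we use the Dirichlet form. Below, $H_1$ is increased whenever necessary.

\begin{lemma}\label{enlarge}
Let $H_1\le H\le N$, and let $\mu=f\pi$ be a probability with $f\le e^H$ and $\cE(\sqrt f)\le H^2/T$. Then there is a set $E$ such that, with $r=H^{99/100}$,
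$$\mu\big(\{f>e^{H/2}\}\setminus E\big)\le1/H,\qquad\pi\big(\dist(\cdot,E)\le r\big)\le e^{-H/4}.$$
\end{lemma}

\begin{proof}
If $H\ge N^{1/100}$, take $E=\{f>e^{H/2}\}$. It has measure at most $e^{-H/2}$, and a ball of radius $r$ has at most $N^{2r}\le e^{H/4}$ points. From now on, $H<N^{1/100}$.

\paragraph{Step 1.} Cut the circle into an even number of consecutive arcs, with lengths between $\ell=\lfloor N^{3/5}\rfloor$ and $2\ell$. Let the Markov kernel $\Pi_1$ shuffle the configuration uniformly and independently in each block formed by the arcs $2b-1$ and $2b$. Let $\Pi_2$ do the same with the arcs $2b$ and $2b+1$, cyclically, and put $\Pi=\Pi_1\Pi_2$.

The symmetric nearest neighbour exclusion process on a segment of length $\cO(\ell)$ has a spectral gap at least $c/\ell^2$, for any number of particles \cite{Qu}. By tensorization and the triangle inequality,
\begin{equation}\label{poin}
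\sum_{\eta,\eta'}\pi(\eta)\Pi(\eta,\eta')\big(\sqrt{f(\eta)}-\sqrt{f(\eta')}\big)^2\le C\ell^2\cE(\sqrt f)\le CN^{-1/4}.
\end{equation}

\paragraph{Step 2.} Call $\eta$ balanced if its density in every block of $\Pi_1$ lies in $[\delta/2,1-\delta/2]$. We claim that
\begin{equation}\label{harn}
\|\Pi(\eta,\cdot)-\Pi(\eta',\cdot)\|_{TV}\le1/4\quad\hbox{if $\eta$ is balanced and }\dist(\eta,\eta')\le r.
\end{equation}
Let $Y_i$ be the number of particles in the first $i$ arcs after applying $\Pi_1$. The $Y_{2b}$ are not random, and they change by at most $r$ when $\eta$ is replaced by $\eta'$. The $Y_{2b-1}$ are independent, and their joint law determines $\Pi(\eta,\cdot)$.

If a block has $n$ particles and arcs of lengths $\ell_1,\ell_2$, the number of particles in its first arc has a hypergeometric law $p_n$, with mean $\bar a$ and variance $\cO(\ell)$. When the density of the block lies in $[\delta/4,1-\delta/4]$ and $|a-\bar a|\le c\ell$,
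$$\frac{p_{n+1}(a)}{p_n(a)}=\frac{(\ell_2-n+a)(n+1)}{(n-a+1)(\ell_1+\ell_2-n)}=1+\cO\Big(\frac{1+|a-\bar a|}\ell\Big).$$
Using Chebyshev's inequality for the other values of $a$, we get $\sum_a(\sqrt{p_{n+1}}-\sqrt{p_n})^2\le C/\ell$.

Thus a unit change of $Y_{2b}$ moves the law of $Y_{2b-1}$ by $\cO(\ell^{-1/2})$ in Hellinger distance. The same is true of $Y_{2b-2}$, by exchanging the two arcs. The squared Hellinger distance is subadditive under products, so the left hand side of (\ref{harn}) is $\cO(r\sqrt N/\ell)=o(1)$.

\paragraph{Step 3.} Put $F=\{f>e^{H/2}/4\}$. Let $E$ be the set of balanced $\eta$ with $\Pi(\eta,F)\ge1/2$. By (\ref{harn}), we have $\Pi(\cdot,F)\ge1/4$ on the $r$-neighbourhood of $E$. As $\Pi$ preserves $\pi$, this neighbourhood has measure at most $4\pi(F)\le16e^{-H/2}$.

If $f(\eta)>e^{H/2}$ and $\Pi(\eta,F)<1/2$, then $\eta$ contributes at least $\pi(\eta)f(\eta)/8$ to (\ref{poin}). These configurations therefore have $\mu$-measure $\cO(N^{-1/4})$. The unbalanced ones have $\mu$-measure at most $e^HNe^{-c\ell}$, by Hoeffding's inequality. The sum is at most $1/H$.
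\end{proof}

\subsection{Reduction of the density}
\begin{lemma}\label{step}
Let $H_1\le H\le N$ and let $\mu\le e^H\pi$ be a probability. There are a time $s\le2H^{-1/20}T$ and a probability $\nu\le e^{2H/3}\pi$ with $\|\mu S(s)-\nu\|_{TV}\le CH^{-1/25}$.
\end{lemma}

\begin{proof}
Let $t=H^{-1/10}T$ and $\mu_s=\mu S(s)=f_s\pi$. Then $f_s\le e^H$, and $\Ent(\mu_s)$ is non-increasing with values in $[0,H]$. Averaging over $s\in[t,t+H^{-1/20}T]$ and using (\ref{diss}), we find $s$ in this interval such that
$$\Ent(\mu_{s-t})-\Ent(\mu_s)\le3H^{19/20},\qquad\cE(\sqrt{f_s})\le H^2/T.$$
Let $E$ and $r$ be given by Lemma \ref{enlarge} for $\mu_s$, and choose
$$\phi=c_0H\big(1-\dist(\cdot,E)/r\big)_+,\qquad\Lambda=H^{1/100}.$$
Proposition \ref{small}, applied to the $r$-neighbourhood of $E$, gives $\mu_{s-t}(S_0(t)e^\phi)\le2$. Hence, by (\ref{eqbasic}),
$$c_0H\mu_s(E)\le\log2+CH^{1/100}H^{19/20}.$$
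It follows that $\mu_s(f_s>e^{H/2})\le CH^{-1/25}$. We take for $\nu$ the measure $\mu_s$ conditioned on $\{f_s\le e^{H/2}\}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Every probability $\mu$ satisfies $\mu\le e^N\pi$. Apply Lemma \ref{step} successively with $H=N$, $2N/3$, $4N/9,\dots$, as long as $H\ge H_0$, where $H_0\ge H_1$. The total time is $\cO(H_0^{-1/20}T)$ and the total error is $\cO(H_0^{-1/25})$. The semigroup preserves upper bounds on densities and contracts the total variation. So for each $\epsilon\in]0,1/8]$ there is $H_0$, independent of $N$ and $\mu$, such that
\begin{equation}\label{warm}
\|\mu S(\epsilon T)-\nu\|_{TV}\le\epsilon\quad\hbox{for some probability }\nu\le e^{H_0}\pi.
\end{equation}
Since $\|\nu S(t)-\pi\|_{TV}\le e^{H_0}\|S(t)\|_{\mathcal L(L^2_0)}$, we deduce that
\begin{equation}\label{mixrel}
t_{\rm mix}(A)\le\epsilon T+C(\epsilon)\,t_{\rm rel}(A).
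\end{equation}

Take first $A=A_0$ and $\epsilon$ small. Then Theorem \ref{thSS}, (\ref{mixrel}) and (\ref{easy}) show that $t_{\rm rel}(A_0)\asymp T$. By Theorem \ref{basic}(a), $t_{\rm rel}(A)\asymp T$ in general, and (\ref{eqmain}) follows from (\ref{easy}) and (\ref{mixrel}). A non-zero eigenvalue $z$ of $A$ satisfies $|e^{zt_{\rm rel}}|\le1/2$, which gives the bound on its real part.

Finally, if $f$ is the density of $\mu S(\epsilon T)$, then (\ref{warm}) implies
$$\pi(\min(f,1))\ge e^{-H_0}\pi(\min(f,e^{H_0}))\ge e^{-H_0}/2.$$
Thus $d(\epsilon T)\le1-e^{-H_0}/2$, and the theorem is proved.

\begin{remark}
Theorem \ref{basic} holds at every density. With Theorem \ref{thSS}, it gives $t_{\rm rel}(A)\le CN^2\min(k,l)^{-1/2}$ for all $0<k<N$. Our bound on the mixing time needs $\delta\le\rho\le1-\delta$. Note also that we bound the spectral gap only from below: since $A$ is not normal, the estimate of $r(A)$ does not by itself produce an eigenvalue.
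\end{remark}

\appendix
\section{Appendix: Proof of Lemma \ref{fast}}

Attach independent exponential weights of mean $1$ to the points of $\Z^2$, and let $g(i,n)=(\sqrt i+\sqrt n)^2$. We use the following result \cite[Theorems 4.1 and 4.2(iii)]{BGZ}. Suppose that $Y-X$ has length $r\ge C$ and a direction in a fixed compact subset of the open first quadrant. Let $G^*(X,Y)$ be the largest weight of an up-right path from $X$ to $Y$ which stays within distance $Cr^{2/3}$ of the segment $[X,Y]$, the last vertex not being counted. Then
\begin{equation}\label{BGZ}
\PP\big(G^*(X,Y)\le g(Y-X)-sr^{1/3}\big)\le Ce^{-cs},\qquad s\ge0.
\end{equation}

\paragraph{Step 1: last passage times.} Let $G(j,n)$ be the time at which $\lambda_j$ passes from $n$ to $n+1$, with $G=0$ on $U_x$. Outside $U_x$, the differences
$$G(j,n)-\max\big(G(j,n-1),G(j+1,n)\big)$$
are exponential variables of mean $1$, independent apart from the periodicity under $(k,l)$. Choose $j_0$ with $h_{j_0}(x)=m(x)$, and represent $(j,n)$ by the point
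$$(j_0-j,\,n-\lambda_{j_0}(x))=\sigma\,(\rho^2,(1-\rho)^2)+\xi\,(-\rho,1-\rho).$$
In these coordinates, the first quadrant does not meet $U_x$, and $G(Z)$ is at least the weight of any up-right path from $0$ to $Z$. The period is $\xi\mapsto\xi+N$. We have $h(j,n)-m(x)=(1-\rho)\sigma$, and $g\ge\sigma-C\xi^2/\sigma$ for $|\xi|\le c\sigma$.

Put $a=K\tau\sqrt N$, so that $N^2/t\le a=o(t)$. The event of the lemma implies $G(Z)\le t$ for a deterministic lattice point $Z$ with $|\xi(Z)|\le N$, whose coordinate $\Sigma=\sigma(Z)$ satisfies $t+C_1a\le\Sigma\le2t$.

\paragraph{Step 2: disjoint corridors.} Let $b=C_3K^{3/2}\tau$, where $C_3\ge1$, so that $b\ge1$. Put $\sigma_i=\frac12\Sigma e^{-i/b}$, for $i$ running from $0$ to the first index for which $\sigma_i\le a$. Write $\bar\sigma=\min(\sigma,\Sigma-\sigma)$. For $1\le\nu\le K$, consider the polygonal line with vertices
$$\sigma\in\{\sigma_i,\Sigma-\sigma_i\},\qquad\xi=\xi(Z)\sigma/\Sigma+\nu C_2(\bar\sigma/b)^{2/3}.$$
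Given $C_2$, we choose $C_3$ so that $(K+1)C_2(\Sigma/b)^{2/3}<N$. The slopes of the edges then satisfy
\begin{equation}\label{slope}
|d\xi/d\sigma|\le CN\Sigma^{-2/3}\bar\sigma^{-1/3}\le C\tau^{-1/3}N^{-1/6}=o(1),
\end{equation}
and so do those of the segments joining the two ends to $0$ and $Z$. An edge $e$ has length $r_e\asymp\bar\sigma/b\ge cN^{1/4}$.

Round the vertices to lattice points. The paths allowed in (\ref{BGZ}) for an edge stay within $C(\bar\sigma/b)^{2/3}$ of it, where $C$ does not depend on $C_2,C_3$ once $N$ is large. We fix $C_2$ so large that the $K$ corridors are disjoint, also modulo the period. The passage times $G^*_e$ of all the edges are then independent.

\paragraph{Step 3: conclusion.} Let $g_e$ be the value of $g$ on the increment along $e$. For each polygonal line,
$$\sum_er_e^{1/3}\le Cb^{2/3}\Sigma^{1/3}\le Ca,$$
and, by (\ref{slope}),
$$\sum_eg_e\ge\Sigma-Ca-CN^2\Sigma^{-4/3}\int_0^\Sigma\sigma^{-2/3}d\sigma\ge\Sigma-Ca.$$
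Take $\theta=c(b/\Sigma)^{1/3}$ with $c$ small, so that $\theta a\asymp b$. By (\ref{BGZ}) and Jensen's inequality,
$$\mathbb E\exp\big(\theta(g_e-G^*_e)\big)\le\exp(C\theta r_e^{1/3}).$$
Hence $\PP(\sum_eG^*_e\le\Sigma-C_1a)\le e^{-b}$ if $C_1$ is large enough. If $G(Z)\le t$, this event occurs for each of the $K$ lines. By independence, the probability of this is at most $e^{-bK}\le\exp(-K^{5/2}\tau)$, which proves the lemma.

\begin{thebibliography}{99}

\bibitem{BLL} J.~Baik, Y.~Liao and Z.~Liu.
\newblock Periodic KPZ fixed point with general initial conditions.
\newblock Preprint.

\bibitem{BL1} J.~Baik and Z.~Liu.
\newblock Fluctuations of TASEP on a ring in relaxation time scale.
\newblock Comm. Pure Appl. Math. 71 (2018), 747--813.

\bibitem{BL2} J.~Baik and Z.~Liu.
\newblock Periodic TASEP with general initial conditions.
\newblock Probab. Theory Related Fields 179 (2021), 1047--1144.

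\bibitem{BGZ} R.~Basu, S.~Ganguly and L.~Zhang.
\newblock Temporal correlation in last passage percolation with flat initial condition via Brownian comparison.
\newblock Comm. Math. Phys. 383 (2021), 1805--1888.

\bibitem{CMS} P.~Caputo, F.~M\"unch and J.~Salez.
\newblock Entropy and curvature: beyond the Peres-Tetali conjecture.
\newblock Trans. Amer. Math. Soc. 378 (2025).

\bibitem{DS} P.~Diaconis and L.~Saloff-Coste.
\newblock Logarithmic Sobolev inequalities for finite Markov chains.
\newblock Ann. Appl. Probab. 6 (1996), 695--750.

\bibitem{Fi} J.A.~Fill.
\newblock Eigenvalue bounds on convergence to stationarity for nonreversible Markov chains, with an application to the exclusion process.
\newblock Ann. Appl. Probab. 1 (1991), 62--87.

\bibitem{GH} S.~Ganguly and M.~Hegde.
\newblock Optimal tail exponents in general last passage percolation via bootstrapping \& geodesic geometry.
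\newblock Probab. Theory Related Fields 186 (2023), 221--284.

\bibitem{GS} L.-H.~Gwa and H.~Spohn.
\newblock Bethe solution for the dynamical-scaling exponent of the noisy Burgers equation.
\newblock Phys. Rev. A 46 (1992), 844--854.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand.
\newblock Improving semigroup bounds with resolvent estimates.
\newblock Integral Equations Operator Theory 93 (2021), article 36.

\bibitem{Ki} D.~Kim.
\newblock Bethe ansatz solution for crossover scaling functions of the asymmetric XXZ chain and the Kardar-Parisi-Zhang-type growth model.
\newblock Phys. Rev. E 52 (1995), 3512--3524.

\bibitem{LY} T.-Y.~Lee and H.-T.~Yau.
\newblock Logarithmic Sobolev inequality for some models of random walks.
\newblock Ann. Probab. 26 (1998), 1855--1873.

\bibitem{MP} K.~Mallick and S.~Prolhac.
\newblock Brownian bridges for late time asymptotics of KPZ fluctuations in finite volume.
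\newblock J. Stat. Phys. 173 (2018), 322--361.

\bibitem{MQR} K.~Matetski, J.~Quastel and D.~Remenik.
\newblock The KPZ fixed point.
\newblock Acta Math. 227 (2021), 115--203.

\bibitem{Qu} J.~Quastel.
\newblock Diffusion of color in the simple exclusion process.
\newblock Comm. Pure Appl. Math. 45 (1992), 623--679.

\bibitem{QS} J.~Quastel and S.~Sarkar.
\newblock Convergence of exclusion processes and the KPZ equation to the KPZ fixed point.
\newblock J. Amer. Math. Soc. 36 (2023), 251--289.

\bibitem{QV} J.~Quastel and B.~Valk\'o.
\newblock $t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\Z$.
\newblock Comm. Math. Phys. 273 (2007), 379--394.

\bibitem{SS} D.~Schmid and A.~Sly.
\newblock Mixing times for the TASEP on the circle.
\newblock arXiv:2203.11896.

\bibitem{Se} S.~Sethuraman.
\newblock An equivalence of $H_{-1}$ norms for the simple exclusion process.
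\newblock Ann. Probab. 31 (2003), 35--62.

\bibitem{Va} S.R.S.~Varadhan.
\newblock Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion.
\newblock Ann. Inst. H. Poincar\'e Probab. Statist. 31 (1995), 273--285.

\bibitem{W} D.~Wei.
\newblock Diffusion and mixing in fluid flow via the resolvent estimate.
\newblock Sci. China Math. 64 (2021), 507--518.

\end{thebibliography}
\end{document}
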